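\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}

\title{Lagrangian unknottedness in cotangent bundles of higher genus surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Arnold \cite{ar} asked whether a Lagrangian surface can be knotted in a small neighbourhood of another one. By Weinstein's theorem this is a question about cotangent bundles. Eliashberg and Polterovich \cite{ep1} showed that Lagrangians homologous to the zero-section of $T^*S^2$ or $T^*T^2$ are smoothly unknotted. For exact Lagrangians, Hamiltonian isotopies were later found by Hind \cite{hind} for $S^2$, by Dimitroglou Rizell, Goodman and Ivrii \cite{dgi} for $T^2$, and by Gao, Wu and Yuan \cite{gwy} for the Klein bottle.

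These proofs rely on foliations by holomorphic spheres. An orientable Lagrangian of higher genus has positive self-intersection, so it lies in no rational or ruled surface and the foliations are not available. We treat this remaining orientable case, and we do so in families.

\begin{theorem}\label{main}
Let $\Sigma$ be a closed orientable surface of genus at least $2$. Every closed connected Lagrangian in $T^*\Sigma$ which is exact, or is homologous to the zero-section, is smoothly isotopic to the zero-section.

More generally, for all $k\ge0$, every smooth family $L_y$, $y\in S^k$, of such Lagrangians extends to a family of smoothly embedded surfaces parametrized by $D^{k+1}$.
\end{theorem}

The isotopies are only smooth. The nearby Lagrangian conjecture predicts a Hamiltonian isotopy in the exact case, and we do not prove this. The closest Hamiltonian result is that of C\^ot\'e and Dimitroglou Rizell \cite{cd} on Lagrangian planes which avoid a cotangent fiber.

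The first assertion of Theorem \ref{main} was announced by Hind and Ivrii in the preprint \cite{hi}, but the argument given there cannot be correct. Its key step, Lemma 2.3 of the arXiv version, uses a finite energy plane having intersection number $1$ with the zero-section. The plane is said to persist when the almost-complex structure is deformed on a compact set, because its asymptotic orbit has minimal period. Now stretch the neck along the unit cotangent bundle of a hyperbolic metric. The planes would converge to a genus $0$ building \cite{behwz} with nonempty bottom level. By exactness every component has a positive puncture, and hence exactly one. The bottom level would then consist of planes asymptotic to contractible closed geodesics, of which there are none.

We use instead Levi-flat hypersurfaces lying over simple geodesics. Their leaves need not close up in $T^*\Sigma$, so we construct long finite pieces in the universal cover. An area estimate keeps every leaf near its geodesic, and this allows us to apply positivity of intersections between different translates. For any almost-complex structure, the hypersurfaces then cut a disk cotangent bundle into balls.

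Filling by holomorphic disks is due to Gromov \cite{gr} and Eliashberg \cite{e1}, and hypersurfaces built from holomorphic curves were applied to Lagrangian knots in \cite{ep2} and \cite{cd}. The device of making a Lagrangian symplectic comes from \cite{ep1}. The use of separating hypersurfaces in the universal cover was suggested by Gabai's work on hyperbolic $3$-manifolds \cite{ga}.

In section $2$ we construct the disks. In section $3$ we cut $T^*\Sigma$ into balls and show that families of surfaces in good position with respect to the cuts can be contracted. In section $4$ we put Lagrangians in good position.

An isotopy in $T^*\Sigma$ can be compressed into a disk bundle containing its endpoints. Together with \cite{ep1} this gives the following.

\begin{corollary}
Every closed connected orientable Lagrangian $L_0$ in a symplectic $4$-manifold has a neighbourhood in which all connected Lagrangians homologous to $L_0$ are smoothly isotopic to $L_0$.
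\end{corollary}

\section{Holomorphic disks over geodesics}

Write $\Sigma=\HH/\Gamma$ and identify vectors with covectors. Let $q$ be the bundle projection, $p$ the fiber variable, $\lambda_0=-p\,dq$ and $\omega=d\lambda_0$. For any Riemannian metric, the formula $J_0v^h=v^v$ on horizontal and vertical lifts defines a compatible almost-complex structure. We put $d^cf=-df\circ J$, so that $dd^c|p|^2=2\omega$ for $J_0$. The covectors over a geodesic with fixed normal component form a $J_0$-holomorphic curve.

Fix $R>0$ and $R'>R+1$, and let $W=\{|p|\le R'\}\subset T^*\HH$ and $M=\partial W$. Let $J_y$, $y\in D^{k+1}$, be a smooth family of compatible almost-complex structures on $T^*\Sigma$, equal to $J_0$ when $y=0$ and outside a compact subset of $\{|p|<R\}$. We lift them to $T^*\HH$.

Choose a geodesic $\gamma_0\subset\HH$ and a point $o\in\gamma_0$. Let $U(r)$ be the ball of radius $r$ about $o$. There are coordinates $(s,\tau)$ centered at $o$ in which the metric is $ds^2+\cosh^2\!s\,d\tau^2$ and $\gamma_0=\{\tau=0\}$. The lines $\gamma_\tau$ of constant $\tau$ are geodesics.

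Given a large $N$, we change the picture far from $o$. Replace $\cosh s$ by a positive function which agrees with it for $|s|\le N+2$ and is constant for $|s|\ge N+3$. The $\gamma_\tau$ remain geodesics, and we use the $J_0$ of the new metric. Cut off the $J_y$ so that they are unchanged over $U(N)$ and equal to $J_0$ except over $U(N+1)$. Let $\theta(s)$ be a convex function vanishing exactly for $|s|\le N+4$, with $\theta(\pm(N+5))>R'^2$. The domain
$$\Omega=\{|p|^2+\theta(s)\le R'^2\}$$
has a defining function which is strictly plurisubharmonic wherever it is at least $R^2$. Let $c$ be the component of $p$ normal to $\gamma_\tau$. The fibers of $(\tau,c):\Omega\to\R^2$ with $|c|<R'$ are $J_0$-holomorphic disks, which we call standard.

\begin{proposition}\label{fill}
There is a submersion $\pi_y=(\tau_y,c_y):\Omega\to\R^2$, depending smoothly on $y$, with $\pi_0=(\tau,c)$ and the following properties.

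(a) The fibers with $|c_y|<R'$ are embedded $J_y$-holomorphic disks, transverse to $\partial\Omega$, of area at most $CN$, where $C$ depends only on $R'$.

(b) We have $\pi_y=(\tau,c)$ wherever $|c|\ge R$ or $|c_y|\ge R$.

(c) We have $\tau_y=\tau$ on $\partial\Omega$. Where $\theta=0$, the boundary of each disk consists of two arcs, each projecting diffeomorphically into $\gamma_\tau$.
\end{proposition}

{\bf Proof of proposition}

Fix $\tau$. The boundaries of the standard disks with $|c|\le R+1$ foliate an annulus $A_\tau\subset\partial\Omega$. They are transverse to the complex tangencies of $\partial\Omega$. Hence $A_\tau$ is totally real and its characteristic foliation consists of arcs joining its two boundary circles. Where $\theta=0$ these arcs are given by $s=\mathrm{const}$.

We apply the method of filling by disks \cite{gr}, \cite{e1} to $A_\tau$; see \cite{gz} for a detailed account. The standard disks with $|c|\ge R$ are $J_y$-holomorphic and take the place of the Bishop disks. Consider $J_y$-holomorphic disks with boundary on $A_\tau$ in the class of the standard ones. By the maximum principle and the Hopf lemma, such a disk lies in $\Omega$, is transverse to $\partial\Omega$, and crosses each characteristic arc exactly once. This excludes disk bubbles, and exactness excludes sphere bubbles. The boundary is a simple curve, so Stokes' theorem bounds the area by that of a standard disk plus $\int_{A_\tau}|\omega|$, which is at most $CN$ in total.

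By positivity of intersections the disks are embedded and pairwise disjoint, and any disk meeting $\{|c|\ge R\}$ is standard. Their normal Maslov index is $0$, so they are regular and nontrivial infinitesimal deformations have no zeros. The continuity method shows that their boundaries foliate $A_\tau$. We label each disk by the value $c_y$ of $c$ at which it crosses a fixed one of the two arcs over $s=0$.

Now let $\tau$ vary. A deformation changing $\tau$ is a normal section on which $d\tau$ is nonzero along the boundary. It therefore has winding number $0$, and so no zeros. Thus the evaluation map of the $2$-parameter family is a local diffeomorphism. It is standard outside a compact set, so it is a diffeomorphism.

\vspace{0.1in}

We call the fibers of $\pi_y$ {\em leaves}, and $\gamma_{\tau_y}$ the {\em axis} of the leaf. A leaf with $|c_y|\le R$ is a {\em middle} leaf. The next estimate is stated so that it can be applied to a degenerating family in section $4$.

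\begin{lemma}\label{area}
Let $\lambda$ be a $\Gamma$-invariant primitive of $\omega$ and $Q:T^*\HH\to\HH$ an equivariant map, equal to $\lambda_0$ and $q$ for $|p|\ge R$. Suppose that on $W$ we have $d(Q,q)\le C_0$ and $|\lambda|\,|dQ|\le C_0$, with norms taken in the invariant metric $\omega(\cdot,J_y\cdot)$. There are $C,\kappa>0$, depending only on $C_0$ and $R'$, such that for large $N$, any leaf $u$ with axis $\gamma$, and any $x\in U(N/4)$,
$$\mathrm{area}\big(u\cap\{d(Q,x)\le1\}\big)\le C\big(e^{-\kappa d(x,\gamma)/2}+Ne^{-\kappa N/2}\big).$$
\end{lemma}

{\bf Proof of lemma}

Put $\kappa=1/(2C_0)$ and $\chi=\max(e^{-\kappa d(Q,x)}-e^{-\kappa N/2},0)$. This function is supported over $U(N)$, and on $u$ we have $|d\chi\wedge\lambda|\le\frac12(\chi+e^{-\kappa N/2})\omega$. Stokes' theorem gives
$$\int_u\chi\,\omega\le2\int_{\partial u}\chi\,\lambda_0+e^{-\kappa N/2}\int_u\omega .$$
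By (c) the boundary integral is at most $2R'\int_\gamma e^{-\kappa d(x,\gamma(s))}ds$, which is at most $Ce^{-\kappa d(x,\gamma)/2}$. By (a) the last term is at most $CNe^{-\kappa N/2}$. The lemma follows.

\vspace{0.1in}

Take $\lambda=\lambda_0$ and $Q=q$, and compare with the monotonicity lemma for holomorphic curves. We obtain a constant $\Delta$, independent of $y$ and of large $N$, such that
\begin{equation}\label{conf}
\mbox{over $U(N/5)$, every leaf projects to within $\Delta$ of its axis.}
\end{equation}

We now compare two such foliations $\pi$ and $\pi'$ for the same $y$, constructed from different geodesics and different cut-offs. Let $U\subset\HH$ be a ball contained in $U(N/5)$ for both constructions.

\begin{lemma}\label{int}
Let $u$ and $v$ be leaves of $\pi$ and $\pi'$. Suppose that the $\Delta$-neighbourhoods of their axes meet only in the interior of $U$. If the axes are disjoint, then $u$ and $v$ are disjoint over $U$. If the axes cross, then over $U$ the interiors of $u$ and $v$ meet in at most one point, and they are transverse there.
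\end{lemma}

{\bf Proof of lemma}

Let $u_U$ be the part of $u$ over $U$. After perturbing $U$ it is a compact surface with corners. Consider $\pi':u_U\to\R^2$, and the line $\Lambda$ of constant $\tau'$ through $\pi'(v)$. By (\ref{conf}) no point of $u_U$ over $\partial U$ maps to $\Lambda$. By (c) the rest of $\partial u_U$ misses $\Lambda$ if the axes are disjoint, and crosses it exactly twice otherwise. In particular, by unique continuation, no open subset of $u_U$ maps to a point of $\Lambda$.

The degree of $\pi'|_{u_U}$ vanishes far out along $\Lambda$. So along $\Lambda$ it is identically $0$ in the first case and at most $1$ in the second. Over $U$ both foliations are holomorphic for the same $J_y$. Hence interior intersections count positively and persist for nearby leaves, and tangencies count at least twice. The lemma follows.

\section{Cutting $T^*\Sigma$ into balls}

Choose two simple closed geodesics which fill $\Sigma$ and have a large number of crossings. They divide $\Sigma$ into many convex polygons, each with a number of sides bounded in terms of the genus. We can therefore delete one open edge from each geodesic so that the four endpoints, and also the four adjacent polygons, are distinct. There remain two arcs $e_1$ and $e_2$, each ending on the interior of the other. The faces of the graph $G=e_1\cup e_2$ are still convex polygons.

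Prolong the $e_i$ slightly to embedded arcs $e_i^+$. Let $j$ denote rotation by $\pi/2$. We fix a vector field $\beta$ on $\Sigma$ such that
\begin{equation}\label{beta}
\langle\nabla_T\beta,jT\rangle<0
\end{equation}
for all $T\ne0$ which are tangent to an $e_i^+$ or based at a vertex. To find $\beta$, note that along an arc (\ref{beta}) says that the normal component of $\beta$ decreases. At a vertex the two normal components can be prescribed independently, and we may take $\nabla\beta=-j$ there.

From now on an {\em arc} is a lift of $e_1$ or $e_2$ to $\HH$. Two arcs are {\em neighbours} if they meet, or both meet a third, or contain sides of the same face. There are finitely many such pairs modulo $\Gamma$.

The geodesics through two neighbours are disjoint unless the arcs themselves meet. This is clear for two arcs of the same family. Otherwise they contain nonadjacent sides $a$ and $b$ of a face. The geodesic through $b$ is disjoint from those through the two sides adjacent to $a$, and so lies between them. It could thus meet the geodesic through $a$ only in $a$ itself, which convexity forbids.

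Choose one lift of each $e_i$ and a point $o$ on it. Translating by $\Gamma$ gives coordinates $(s_e,\tau_e)$ for every arc $e$. Call $\{|\tau_e|\le3\eta\}$ the {\em slab} of $e$. Let $V_e$ be the rectangle on which $|\tau_e|\le2\eta$ and $s_e$ lies in the range of $e^+$. We fix $\eta>0$ so small that the following hold.

\begin{enumerate}
\item[(i)] Slabs of neighbours have no common point at infinity. The axes in one slab either all miss the axes in the other, or all cross them at an angle at least some $\vartheta>0$.
\item[(ii)] The half-planes defining a face, each enlarged by the corresponding slab, have no common point at infinity.
\item[(iii)] The strip $\{|\tau_e|\le2\eta\}$ meets the faces with a side in $e$, and the arcs meeting $e$, only inside $V_e$. Inequality (\ref{beta}) holds on $V_e$ for $T=\partial_{s_e}$.
\end{enumerate}

We also require $R'>2R/\sin\vartheta$. Then a covector of length $R'$ cannot have normal component at most $R$ for two crossing axes as in (i).

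Apply Proposition \ref{fill} to the two chosen arcs and translate by $\Gamma$. This gives a foliation $\pi_{e,y}$ for every arc. For $i=1,2$ let $\ell_{i,y}\subset(-\eta,\eta)\times\R$ be a smooth family of properly embedded curves, equal to $\{\tau=0\}$ when $y=0$ and where $|c|\ge R$. If $e$ lifts $e_i$, its {\em wall} is the Levi-flat hypersurface
$$H_{e,y}=\pi_{e,y}^{-1}(\ell_{i,y}).$$
The {\em block} of a face is the set of points of $W$ lying on the inner side of the walls of all its sides.

These definitions are to be read over a large ball around the arcs in question. By (\ref{conf}), (i) and (ii), the blocks and the intersections of neighbouring walls lie at bounded distance from these arcs, independently of $N$. So for large $N$ the choice of ball is immaterial and Lemma \ref{int} applies to all neighbours.

\begin{lemma}\label{tile}
Walls of neighbours are disjoint unless the arcs meet, in which case they intersect transversally in a disk, which we call a corner. Each middle leaf of the one wall then meets each middle leaf of the other exactly once. The blocks are $4$-balls with corners, depending smoothly on $y$, and they tile $W$ in the pattern in which the faces tile $\HH$.
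\end{lemma}

{\bf Proof of lemma}

Disjointness, and transversality in the interior of $W$, follow from Lemma \ref{int}. Each wall is transverse to $M$. At a point of $M$ on two crossing walls, (b) and the choice of $R'$ show that at most one of the two leaves is a middle leaf. So one of the walls is standard near this point, being the preimage of a geodesic. By (c) the boundary of the other leaf crosses it transversally. Thus the two walls and $M$ are mutually transverse.

No three walls of a block meet, since two of the three would belong to the same family. Hence blocks, corners, and the segments of a wall between consecutive corners all vary by isotopy with $y$. At $y=0$ they are the preimages in $W$ of the faces, vertices and edges of $G$. For the same reason, a middle leaf meets each wall segment in a disk.

By Lemma \ref{int}, the interior of a corner embeds in $\ell_{1,y}\times\ell_{2,y}$. Its boundary avoids the square of pairs of middle leaves. The image covers this square at $y=0$, and therefore does so for all $y$.

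Finally, glue one block for each face of $G$ along the wall segments, in the pattern found at $y=0$. The blocks adjacent to a segment or a corner fill a neighbourhood of it exactly once. So we obtain a compact manifold with a local homeomorphism to $W/\Gamma$. This covering has degree $1$ at $y=0$, and hence for all $y$.

\vspace{0.1in}

A {\em ribbon} for the parameter $y$ is a germ of embedded surface in the interior of $W/\Gamma$ along a copy of $G$, with the following properties. Each vertex lies in the corresponding corner, on middle leaves. Each edge lies in the corresponding wall segment and meets the corners only at its ends. The surface is transverse to the walls, and we orient it so that blocks are arranged on it as faces are on $\Sigma$. Finally we require that
\begin{equation}\label{pos}
\nu\wedge(-\nu\circ J_y)>0
\end{equation}
on its tangent plane, for every $\nu\ne0$ conormal to the wall at a point of an edge, or to the corner at a vertex. Along an edge this says that the edge crosses the leaves transversally in a prescribed direction. By (\ref{beta}), the graph of a small positive multiple of $\beta$ gives a ribbon for $y=0$.

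A closed surface is in {\em good position} if it contains a ribbon and meets each block in a disk which is symplectic for some closed $2$-form taming $J_y$.

\begin{proposition}\label{ext}
Let $S_y$, $y\in S^k$, be a smooth family of surfaces in good position, with a smooth family of taming forms $\omega_y$. Then the $S_y$ extend to a family of embedded surfaces parametrized by $D^{k+1}$.
\end{proposition}

{\bf Proof of proposition}

We first extend the ribbons. A ribbon is built by four successive choices.

\begin{enumerate}
\item Two middle leaves at each vertex, in monotone order along $e_1$ and along $e_2$. These choices form a convex set, and by Lemma \ref{tile} they determine the vertices. Here we use that the $e_i$ are not closed.
\item A tangent plane at each vertex. Let $\nu_1,\nu_2$ be conormals to the two walls. In the linear coordinates $\nu_1,\nu_2,\nu_1\circ J_y,\nu_2\circ J_y$, the plane is the graph of a $2\times2$ matrix, and (\ref{pos}) is a convex condition on this matrix.
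\item The edges. These are sections, over intervals of leaves, of the disk bundles formed by the wall segments, with prescribed $1$-jets at the ends.
\item A germ of surface along the edges, transverse to the walls.
\end{enumerate}

Each choice is made in a contractible space, varying locally trivially with $y$ and the earlier choices. So the given ribbons extend over $D^{k+1}$, and we may take the ribbon at $y=0$ to be the one coming from $\beta$. The forms $\omega_y$ also extend, since taming is a convex condition.

Next we round the blocks. Let $\rho$ be a defining function for a wall, pulled back from the leaf space. Let $\sigma$ be a function with no critical points on the leaves, obtained by transporting $s$ along an isotopy from the standard foliation. On the complex tangencies of its level sets, the Levi form of $\rho+\epsilon e^{m\sigma}$ is
$$\epsilon e^{m\sigma}\big(m^2|d\sigma|^2+O(m)\big)+O(\epsilon^2).$$
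This is positive for $m$ large and then $\epsilon$ small. After composing with a convex function we have a strictly plurisubharmonic function near the wall. Take the regularized maximum of these functions and $|p|^2-R'^2$. It has a sublevel set $B_y$ which is a smooth strictly pseudoconvex ball, lying in the interior of the block and as close to it as we please.

The complex tangencies of $\partial B_y$ form a contact structure on which $\omega_y$ is positive. The ribbon meets $\partial B_y$ in a knot $K_y$. The conormal of $\partial B_y$ along $K_y$ is close to one of the covectors $\nu$ in (\ref{pos}), so $K_y$ is positively transverse to the contact structure. It is unknotted for $y=0$, and so for all $y$. For $y\in S^k$ it bounds the symplectic disk $S_y\cap B_y$.

By the lemma below, these disks extend over $D^{k+1}$. The balls $B_y$ are disjoint by Lemma \ref{tile}. Joining the disks to the part of the ribbon outside the balls, and smoothing the seams, we obtain the required embedded surfaces.

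\begin{lemma}\label{ball}
Let $(B_y,\omega_y)$, $y\in D^{k+1}$, be a family of symplectic $4$-balls. Suppose that $\omega_y$ is positive on a positive contact structure $\xi_y$ on $\partial B_y$, and let $K_y$ be a family of positively transverse unknots. Then any family of symplectic disks bounded by $K_y$, $y\in S^k$, extends over $D^{k+1}$ to a family of smooth properly embedded disks bounded by $K_y$.
\end{lemma}

{\bf Proof of lemma}

The parameter space is contractible, so by Gray's theorem and contact isotopy extension we may assume that the ball, $\xi$ and $K$ are independent of $y$. Being weakly fillable, $\xi$ is tight \cite{e1}, and so is the standard structure on $S^3$ \cite{e2}. As $K$ bounds a symplectic disk, its self-linking number is $-1$. By \cite{e3} we may take it to be a Hopf circle.

Let $\alpha$ be the standard contact form and write $\omega_y|_{S^3}=d\mu_y$. Following \cite{e4}, attach a long collar with the form $d(f(t)\mu_y+t\alpha)$, where $f$ passes slowly from $1$ to $0$ at large $t$. This form is symplectic, as is the cylinder over $K$. We can now cap off with a neighbourhood of a line $\ell_\infty\subset\mathbb CP^2$. For $y\in S^k$ the given disk closes up to a symplectic sphere, which coincides near $\ell_\infty$ with a fixed disk $F$.

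The closed manifold has $b_2=1$ and contains a symplectic sphere of square $1$, so it is $\mathbb CP^2$ \cite{mc}. Choose a family of tame almost-complex structures, standard near $\ell_\infty$, which make the given spheres holomorphic for $y\in S^k$. By \cite{gr} there is for each $y$ a unique holomorphic line tangent to $F$ at $F\cap\ell_\infty$. It is embedded, depends smoothly on $y$, and meets $\ell_\infty$ nowhere else. A small isotopy makes these lines agree with $F$ near $\ell_\infty$. Removing a neighbourhood of $\ell_\infty$ and compressing the collar back into the ball gives the extension.

\section{Lagrangian surfaces in $T^*\Sigma$}

The first assertion of Theorem \ref{main} is the case $k=0$ of the second, so let $L_y$, $y\in S^k$, be given. The projection $L_y\to\Sigma$ is a homotopy equivalence. For exact Lagrangians see \cite{ak}. If $L_y$ is homologous to the zero-section then $\chi(L_y)=-L_y\cdot L_y=\chi(\Sigma)$, and a map of degree $\pm1$ between surfaces of equal genus is a homotopy equivalence. Translating by harmonic $1$-forms, we may assume that every $L_y$ is exact.

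The identity component of $\mathrm{Diff}(\Sigma)$ is contractible \cite{ee}. So after dilating the fibers there is a family of Weinstein embeddings
$$\iota_y:\{|p|\le3\}\to T^*\Sigma,$$
homotopic to the inclusion and taking the zero-section to $L_y$. Choose $R$ so that their images lie in $\{|p|<R\}$, and then choose $R'$ as in section $3$. We lift the $\iota_y$ equivariantly and use them as coordinates $(x,p)$ near $L_y$. Extend $x$ to an equivariant map $Q$ as in Lemma \ref{area}. By exactness the form $-p\,dx$ extends to a primitive $\lambda$ as in that lemma.

For $0<\delta<1$ define $J_y$ in these coordinates by
$$J_yv^h=(Av)^v,\qquad A=\big(\delta I+\delta^{-1}p\otimes p\big)^{\phi(|p|)},$$
where $\phi$ decreases from $1$ on $[0,1]$ to $0$ on $[2,3]$. Extend $J_y$ to $T^*\Sigma$ independently of $\delta$, and then extend the family over $D^{k+1}$ as in section $2$.

Let $a\ge b$ be the eigenvalues of $A$, where $a$ belongs to the direction of $p$. Then $ab\ge\max(\delta^2,|p|^2/9)$, while $|\lambda|=|p|/\sqrt a$ and $|dQ|=1/\sqrt b$. This has two consequences. For $y\in S^k$, Lemma \ref{area} holds with constants independent of $\delta$. Also, for small $\delta$, the closed form
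$$\omega_y=\omega+\tfrac12\delta\,Q^*dA$$
tames $J_y$ on $W$, where $dA$ is the hyperbolic area form.

On $\{|p|\le1\}$ put $P=p/\delta$. In the coordinates $(x,P)$ we have $A=I+P\otimes P$, independently of $\delta$. This is the adapted complex structure of \cite{gs}, \cite{ls}. Indeed, regard $\HH$ as a hyperboloid in $\R^{2,1}$. Differentiating along the horizontal and vertical directions shows that
$$Z=\frac{x+iP}{\sqrt{1+|P|^2}}$$
is a holomorphic embedding into the quadric $\langle Z,Z\rangle=-1$. If $n$ is the unit normal to the plane of a geodesic $\gamma$, then $\Phi=\langle Z,n\rangle$ is holomorphic and
\begin{equation}\label{re}
|\mathrm{Re}\,\Phi|=\frac{\sinh d(x,\gamma)}{\sqrt{1+|P|^2}}.
\end{equation}
We call the curves $\{\Phi=it\}$, $|t|<1$, the {\em model curves} over $\gamma$.

\begin{lemma}\label{rigid}
Let $e$ be an arc, $E$ a compact set in the coordinates $(x,P)$ on which $|P|\le\frac12\sin\vartheta$, and $\epsilon'>0$. If $\delta$ is sufficiently small, and then $N$ sufficiently large, the following holds for all $y\in S^k$. If a leaf $u$ of $\pi_{e,y}$ contains a point $(x,P)\in E$, then its axis passes within $\epsilon'$ of $x$. If moreover the axis lies in the slab of $e$, then $u\cap E$ lies in a single graph which is $\epsilon'$-close in $C^1$ to a model curve over that axis.
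\end{lemma}

We first deduce the theorem, and prove Lemma \ref{rigid} at the end of the section.

\vspace{0.1in}

{\bf Proof of Theorem \ref{main}}

Let $S_y$ be the surface $\{P=\epsilon\beta(x)\}$, for a small fixed $\epsilon>0$. The family $S_y$ is isotopic to the family $L_y$, and $S_y$ is symplectic for $\omega_y$ with the orientation of $\Sigma$. By Proposition \ref{ext}, it suffices to choose the curves $\ell_{i,y}$ so that the $S_y$ are in good position.

Let $e$ lift $e_i$. By (iii), each model curve over an axis in the slab of $e$ meets $S_y|_{V_e}$ at most once, and transversally. The same is true over a slightly larger rectangle. So by Lemma \ref{rigid}, for small $\delta$, the map $\pi_{e,y}$ embeds $S_y|_{V_e}$ as a closed disk $\mathcal R$ in $\{|c|<R\}$. Moreover the function $\tau_y$ is within $\eta/10$ of $\tau_e(x)$ on the part of $S_y$ over $V_e$ and over the faces meeting $e$.

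The disk $\mathcal R$ therefore crosses the strip $\Pi=(-\eta,\eta)\times\R$. Exactly two arcs of $\partial\mathcal R$ cross $\Pi$, and each contains one endpoint of the arc $\pi_{e,y}(S_y|_{e^+})$. These endpoints thus adjoin the two unbounded components of $\Pi\setminus\mathcal R$, which are simply connected. We can prolong the arc through these components to a curve $\ell_{i,y}$ as in section $3$, with
$$\ell_{i,y}\cap\mathcal R=\pi_{e,y}(S_y|_{e^+}).$$
The space of such prolongations is contractible, so they can be chosen smoothly in $y\in S^k$. The space of all curves allowed in section $3$ is also contractible, so the family extends over $D^{k+1}$.

Over $V_e$ the wall $H_{e,y}$ now meets $S_y$ exactly in $S_y|_{e^+}$. By (iii), a point of an adjacent face or a crossing arc which is not in $V_e$ has $|\tau_e|>2\eta$, and so the point of $S_y$ above it lies on the expected side of the wall. Hence the edges and vertices of $S_y|_G$ lie in the correct wall segments and corners. The part of $S_y$ over an open face lies in the interior of the corresponding block. As the blocks tile, $S_y$ meets each block in exactly the disk over its face.

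It remains to check (\ref{pos}). Along $S_y|_{e^+}$, the tangent space of the wall is spanned by the tangents to this curve and to the leaf. By Lemma \ref{rigid} it converges to the tangent space of $\{x\in e^+\}$ as $\delta\to0$. So it is enough to consider $\nu=\langle jT,dx\rangle$ with $T$ a unit vector as in (\ref{beta}). On $S_y$, in the coordinates $(x,P)$,
$$\nu\wedge(-\nu\circ J_y)=\big(-\epsilon\langle\nabla_T\beta,jT\rangle+O(\epsilon^3)\big)\,dA>0 .$$
Thus the $S_y$ are in good position, and the theorem follows.

\vspace{0.1in}

{\bf Proof of Lemma \ref{rigid}}

Let $u$ be a leaf with axis $\gamma$ which meets $E$. Constants denoted $C$ are independent of $\delta$, $y$ and $u$, but $N$ is always taken large in terms of $\delta$.

{\em Confinement near $L_y$.} On the shell $2\le|p|\le3$ the structure $J_y$ does not depend on $\delta$. By Lemma \ref{area} and monotonicity there is a $\Delta_0>0$, independent of $\delta$, such that $d(x,\gamma)\le\Delta_0$ at the points of $u$ with $|p|=5/2$ over $U(N/5)$. We claim that the same bound holds at points with $|p|\le5/2$ over $U(N/10)$.

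In this region the preimage of any geodesic is Levi-flat. Its leaves are tangent to $T^h$ and $(AT)^v$, where $T$ is the unit tangent to the geodesic, and these fields commute because $A$ is invariant under translation along the geodesic. Given a point of $u$ over $x_0$, foliate $\HH$ by the geodesics orthogonal to the perpendicular from $x_0$ to $\gamma$. Let $\sigma$ label them by signed distance from $\gamma$, so that $\sigma\le d(\cdot,\gamma)$ with equality at $x_0$. The level sets of $\sigma(x)$ are foliated by holomorphic curves. By positivity of intersections, $\sigma(x)$ satisfies the maximum principle on $u$. By (\ref{conf}), the part of $u$ over $U(N/6)$ with $|p|\le5/2$ and $\sigma\ge\Delta_0$ stays away from $\partial U(N/6)$. Hence $\sigma(x_0)\le\Delta_0$, as claimed.

{\em Distance to the axis.} The function
$$h=-\mathrm{Re}\,\langle Z,o\rangle=\frac{\cosh d(x,o)}{\sqrt{1+|P|^2}}$$
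is pluriharmonic. Consider the part of $u$ with $|P|\le1/\delta$ and $x\in U(N/10)$. By (\ref{re}) we have $|\mathrm{Re}\,\Phi|\le\delta\sinh\Delta_0$ where $|P|=1/\delta$. For large $N$ we have $|\mathrm{Re}\,\Phi|\le\delta h$ where $d(x,o)=N/10$. The maximum principle gives $|\mathrm{Re}\,\Phi|\le\delta(\sinh\Delta_0+h)$. So on any fixed compact set in the coordinates $(x,P)$,
\begin{equation}\label{small}
|\mathrm{Re}\,\Phi|\le C\delta\quad\mbox{on }u.
\end{equation}
This proves the first assertion.

{\em Area.} We use the K\"ahler metric of $\omega/\delta=d(-P\,dx)$, which is independent of $\delta$. In this metric $|P\,dx|<1$, and both $x$ and $\mathrm{arcsinh}|P|$ are $1$-Lipschitz. Let $\mathcal A(r)$ be the area of $u$ in the ball of radius $r$ about $(o,0)$, for $r\le r_\delta=\mathrm{arcsinh}(1/\delta)$. By Stokes' theorem and the coarea formula, $\mathcal A\le\mathcal A'$.

The part of $u$ in the largest ball projects into $U(r_\delta)$ and within $\Delta_0$ of $\gamma$. So Lemma \ref{area} gives $\mathcal A(r_\delta)\le Cr_\delta/\delta$. Therefore
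$$\mathcal A(r)\le e^{r-r_\delta}\mathcal A(r_\delta)\le Ce^rr_\delta .$$
On fixed compact sets the area of $u$ is thus $O(r_\delta)$.

{\em Sheets.} As $\mathrm{Re}\,\Phi$ is harmonic on $u$, (\ref{small}) and the Caccioppoli inequality give $\int_u|d\Phi|^2\le C\delta^2r_\delta$ over any fixed compact set. Hence $\int_u|d\Phi|\le C\delta r_\delta$ there. A regular level curve of $\mathrm{Im}\,\Phi$ on $u$ cannot close up, since $\mathrm{Re}\,\Phi$ is strictly monotone along it. It must therefore travel a definite distance before leaving a larger compact set. By the coarea formula, the set of values of $\mathrm{Im}\,\Phi$ taken on $u$ in a fixed compact set has measure at most $C\delta r_\delta$, which tends to $0$.

Let $z=\langle Z,m\rangle$, where $m$ is a real null vector orthogonal to $n$. Then $(z,\Phi)$ are holomorphic coordinates near the model curves, and for a suitable sign of $m$ each model curve maps onto the half-plane $\mathrm{Re}\,z>0$. Fix a large closed disk $D$ in this half-plane. By (\ref{small}) and the last estimate, every point of $u$ with $z\in D$ and $|\mathrm{Im}\,\Phi|\le\frac34\sin\vartheta$ lies in a piece of $u$ which is a finite branched cover of $D$, and on which the oscillation of $\Phi$ tends to $0$ with $\delta$. These pieces contain $u\cap E$.

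{\em Degree.} Suppose now that $\gamma$ lies in the slab of $e$. Choose an arc $e'$ meeting $e$ at a point $x_1$, and let $v$ be the leaf of $\pi_{e',y}$ through $(x_1,0)$. Everything above applies to $v$. Its axis tends to the geodesic through $e'$, and it has a piece of degree at least $1$ close to the model curve $\{\Phi'=0\}$ over that geodesic. This model curve crosses every model curve over $\gamma$ with $|t|\le\frac34\sin\vartheta$ transversally, within a fixed compact set. If $D$ is large enough, pieces of $u$ of total degree $d$ thus contribute at least $d$ to the intersection number of $u$ and $v$. By Lemma \ref{int}, $d\le1$.

So there is a single piece, and it is the graph of a holomorphic function $\Phi(z)$ whose oscillation tends to $0$. The Cauchy estimates give the required $C^1$ bound.

\begin{thebibliography}{99}

\bibitem{ak} M. Abouzaid and T. Kragh, Simple homotopy equivalence of nearby Lagrangians, {\it Acta Math.} 220 (2018), 207--237.

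\bibitem{ar} V. I. Arnold, First steps in symplectic topology, {\it Russian Math. Surveys} 41 (1986), no. 6, 1--21.

\bibitem{behwz} F. Bourgeois, Y. Eliashberg, H. Hofer, K. Wysocki and E. Zehnder, Compactness results in symplectic field theory, {\it Geom. Topol.} 7 (2003), 799--888.

\bibitem{cd} L. C\^ot\'e and G. Dimitroglou Rizell, Symplectic rigidity of fibers in cotangent bundles of open Riemann surfaces, arXiv:2004.04233.

\bibitem{dgi} G. Dimitroglou Rizell, E. Goodman and A. Ivrii, Lagrangian isotopy of tori in $S^2\times S^2$ and $\mathbb CP^2$, {\it Geom. Funct. Anal.} 26 (2016), 1297--1358.

\bibitem{ee} C. Earle and J. Eells, A fibre bundle description of Teichm\"uller theory, {\it J. Differential Geom.} 3 (1969), 19--43.

\bibitem{e1} Y. Eliashberg, Filling by holomorphic discs and its applications, in {\it Geometry of low-dimensional manifolds, 2}, London Math. Soc. Lecture Note Ser. 151 (1990), 45--67.

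\bibitem{e2} Y. Eliashberg, Contact $3$-manifolds twenty years since J. Martinet's work, {\it Ann. Inst. Fourier} 42 (1992), 165--192.

\bibitem{e3} Y. Eliashberg, Legendrian and transversal knots in tight contact $3$-manifolds, in {\it Topological methods in modern mathematics}, Publish or Perish (1993), 171--193.

\bibitem{e4} Y. Eliashberg, A few remarks about symplectic filling, {\it Geom. Topol.} 8 (2004), 277--293.

\bibitem{ep1} Y. Eliashberg and L. Polterovich, Unknottedness of Lagrangian surfaces in symplectic $4$-manifolds, {\it Internat. Math. Res. Notices} (1993), no. 11, 295--301.

\bibitem{ep2} Y. Eliashberg and L. Polterovich, Local Lagrangian $2$-knots are trivial, {\it Ann. of Math.} 144 (1996), 61--76.

\bibitem{ga} D. Gabai, On the geometric and topological rigidity of hyperbolic $3$-manifolds, {\it J. Amer. Math. Soc.} 10 (1997), 37--74.

\bibitem{gwy} Y. Gao, W. Wu and T. Yuan, Nearby Lagrangians in the cotangent bundle of the Klein bottle, arXiv:2611.01506.

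\bibitem{gz} H. Geiges and K. Zehmisch, Eliashberg's proof of Cerf's theorem, {\it J. Topol. Anal.} 2 (2010), 543--579.

\bibitem{gr} M. Gromov, Pseudo holomorphic curves in symplectic manifolds, {\it Invent. Math.} 82 (1985), 307--347.

\bibitem{gs} V. Guillemin and M. Stenzel, Grauert tubes and the homogeneous Monge--Amp\`ere equation, {\it J. Differential Geom.} 34 (1991), 561--570.

\bibitem{hind} R. Hind, Lagrangian isotopies in Stein manifolds, arXiv:math/0311093; published as Lagrangian unknottedness in Stein surfaces, {\it Asian J. Math.} 16 (2012).

\bibitem{hi} R. Hind and A. Ivrii, Isotopies of high genus Lagrangian surfaces, arXiv:math/0602475.

\bibitem{ls} L. Lempert and R. Sz\H{o}ke, Global solutions of the homogeneous complex Monge--Amp\`ere equation and complex structures on the tangent bundle of Riemannian manifolds, {\it Math. Ann.} 290 (1991), 689--712.

\bibitem{mc} D. McDuff, The structure of rational and ruled symplectic $4$-manifolds, {\it J. Amer. Math. Soc.} 3 (1990), 679--712.

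\end{thebibliography}

\end{document}
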